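# Non-equilibrium fluctuations of the anharmonic chain with momentum exchange

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a chain of $n$ anharmonic oscillators in which neighbouring momenta are exchanged at a fixed rate, so that length, momentum and energy are conserved. The potential is fixed and may be the quartic Fermi–Pasta–Ulam–Tsingou (FPUT) potential. Around any smooth solution of the Euler equations with non-degenerate thermal expansion, we prove that the fluctuation fields converge to the solution of the linearized Euler equations. We also prove that the relative entropy with respect to the local Gibbs state is $o(\sqrt n)$, and that the Green–Kubo thermal conductivity is infinite.

## 1. Introduction

### 1.1 The model

A configuration is $\eta=(r_x,p_x)_{x\in\mathbb Z/n\mathbb Z}$. Let $\sigma_i$ exchange $p_{i-1}$ and $p_i$, and put $D_if=f\circ\sigma_i-f$. Fix $\gamma>0$. The process has generator $n(A+\gamma S)$, where
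$$A=\sum_x (p_x-p_{x-1})\partial_{r_x}+\big(V'(r_{x+1})-V'(r_x)\big)\partial_{p_x},\qquad S=\sum_iD_i .$$
We make the following assumption on the potential.

**(V)** $V\ge1$ is smooth, each derivative grows at most polynomially, and for some $q\in[2,4]$ and $c,C>0$,
$$|V''(r)|\le C(1+|r|)^{q-2},\qquad rV'(r)\ge c|r|^q-C .$$

Up to an additive constant, this covers every quartic polynomial with positive leading coefficient. Convexity is not required.

The conserved densities are $u_x=(r_x,p_x,e_x)$, with $e_x=p_x^2/2+V(r_x)$. They satisfy
$$Au_x=j_{x-1}-j_x,\qquad j_x=-\big(p_x,\ V'(r_{x+1}),\ p_xV'(r_{x+1})\big).$$
Let $\nu_\lambda$ be the product measure with one-site density proportional to $e^{\lambda\cdot u}$. We write $\lambda=(\beta\tau,\beta v,-\beta)$ and $T=1/\beta$. Put $\bar u=\nu_\lambda(u)$, $\bar\jmath=\nu_\lambda(j)=-(v,\tau,v\tau)$ and $J=\partial\bar\jmath/\partial\bar u$.

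Fix a smooth profile $\lambda(t,X)$ on $[0,t_*]\times\mathbb T$ solving the Euler equations
$$\partial_t\bar u+\partial_X\bar\jmath=0 .$$
Let $\mu_t$ be the product measure with parameter $\lambda(t,x/n)$ at site $x$. The fluctuation field is
$$Y^n_t(H)=n^{-1/2}\sum_xH(x/n)\cdot\big(u_x(t)-\bar u(t,x/n)\big).$$
Let $\mathcal U_t$ be the solution operator of the linearized Euler equations $\partial_tY+\partial_X(JY)=0$.

### 1.2 Results

The thermal expansion is measured by
$$\alpha(\lambda)=\operatorname{Cov}_{\nu_\lambda}\big(r,V(r)-\tau r\big)=T^2\,\partial_T\nu_\lambda(r)\big|_{\tau}.$$
Our non-degeneracy condition is:

**(N)** For almost every $(t,X)$, either $\alpha(\lambda(t,X))\ne0$ or $\partial_X\beta=\partial_Xv=0$.

**Theorem 1.** *Assume (V) and (N), and start the process from $\mu_0$. For every $\varepsilon>0$ there is $c>0$ such that, for large $n$,*
$$\mathbb P\Big(\sup_{t\le t_*}\|Y^n_t-\mathcal U_tY^n_0\|_{H^{-4}}>\varepsilon\Big)\le e^{-c\sqrt n}.\tag{1.1}$$
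*Consequently:*

1. *The supremum in (1.1) tends to $0$ in every $L^p$, $p<\infty$. The process $Y^n$ converges in law in $D([0,t_*];H^{-4})$ to $(\mathcal U_tY_0)_t$, where $Y_0$ is Gaussian white noise with covariance matrix $\operatorname{Cov}_{\nu_{\lambda(0,X)}}(u)$.*
2. *$\sup_{t\le t_*}\operatorname{Ent}(\operatorname{Law}(\eta_t)\,|\,\mu_t)=o(\sqrt n)$.*
3. *For any initial law with entropy $o(\sqrt n)$ relative to $\mu_0$, the supremum in (1.1) tends to $0$ in probability.*

**Theorem 2.** *Assume (V), and fix any $T>0$, any $\tau$, and $v=0$. Let $I=\sum_xp_x(V'(r_{x+1})-\tau)$ and*
$$\mathcal K_n(z)=\frac1{nT^2}\big(I,(z-A-\gamma S)^{-1}I\big)_{L^2(\nu_\lambda)} .$$
*Then $\lim_{z\downarrow0}\liminf_{n\to\infty}\mathcal K_n(z)=\infty$. That is, the Green–Kubo conductivity is infinite.*

Condition (N) holds in the following cases.

- **Equilibrium, for every $V$.**
- **Every smooth solution, if $V''$ is positive and strictly monotone.** Let $W=V-\tau r$, and let $c(E)$ be the midpoint of $[r_-,r_+]=\{W\le E\}$. Since $\int_{r_-}^{r_+}W'=0$, the trapezoid inequality gives $W'(r_-)+W'(r_+)$ a fixed strict sign. So $c$ is strictly monotone. The mean of $r$ is the average of $c(E)$ with weight $(r_+-r_-)e^{-\beta E}dE$, and therefore $\alpha\neq0$.
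- **FPUT solutions off an exceptional set.** Here $\alpha$ is real-analytic and not identically zero. Indeed, for large $\tau$, $\alpha\sim-T^2V'''/(2V''^2)$ as $T\to0$, with derivatives evaluated at the minimizer of $W$. So (N) holds for solutions avoiding a proper analytic set, and for every analytic solution not contained in that set.

Some such condition should be necessary. For the harmonic chain $\alpha\equiv0$, and temperature evolves on the time scale $n^{3/2}$ [JKO]. This suggests a correction of order exactly $n^{-1/2}$ on the Euler scale. We do not treat this degenerate case, nor times after shocks form.

### 1.3 Previous results

For this model with $V$ of quadratic growth, Braxmeier-Even and Olla [BO] proved the Euler limit with entropy $o(n)$, following [Y, OVY]. Their argument requires the currents to be bounded by the energy, which excludes the quartic potential.

Olla and Xu [OX] proved *equilibrium* fluctuations for uniformly convex $V$ of quadratic growth, with a noise that also acts on positions. They list two open problems: noise acting only on velocities, and fluctuations out of equilibrium.

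Xu [X] proved non-equilibrium fluctuations when the anharmonicity vanishes faster than $n^{-1/5}$. The noise there acts on positions and destroys energy conservation, and the limit equation has constant coefficients. Fixed anharmonicity and momentum noise are both left open. For momentum exchange, Hayashi and Olla [HO] treat equilibrium fluctuations with vanishing anharmonicity.

In other models, non-equilibrium fluctuations are known on the Euler scale for totally asymmetric exclusion [R], and on the diffusive scale for several exclusion processes [JM, GE]. Deterministic transport of fluctuations by the Euler flow is a postulate of ballistic macroscopic fluctuation theory [DPSY].

Theorem 1 addresses both problems of [OX, X] at once, in the standard model with three conservation laws. There is no small parameter. To my knowledge, it is new even in equilibrium, and for quartic $V$ even the implied law of large numbers is new.

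For Theorem 2, Basile, Bernardin and Olla [BBO] proved divergence for harmonic chains with conservative noise, and upper bounds for anharmonic ones. Divergence is also known for a related model with exponential interaction [BG], and is predicted in general [Sp].

### 1.4 Method

Estimates based on the noise produce two errors, $n/L$ and $L$, where $L$ is a block size. They stop at $\sqrt n$, which is exactly the size of the fluctuations. To go below it, we show that correlations on the scale $\sqrt n$ are destroyed by the infinite conductivity.

Section 2 constructs local functions expressing this fact. Section 4 reduces the currents to products of block averages, using a virial identity that compensates for the absence of noise on positions. Section 5 controls large values. Section 6 shows that correlations on the scale $\sqrt n$ do not depend on the distance. They are then bounded by the entropy itself, and Gronwall's lemma concludes.

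We use Yau's entropy method [Y] in the pathwise form of Jarzynski's identity [J], and the flow and Feynman–Kac arguments of Jara and Menezes [JM]. The decomposition in Proposition 2.3 is of Varadhan's non-gradient type [V]. Its leading term is quadratic in the conserved fields, as in the superdiffusivity bounds of [LQSY, D]. The proofs use only standard facts beyond what is shown here.

## 2. Local functions in equilibrium

### 2.1 Notation

Fix $\nu=\nu_\lambda$ and work on $\mathbb Z$. Let $\mathcal C$ be the algebra generated by the $p_x$ and by smooth functions of a single $r_x$ with polynomially bounded derivatives. Write $a_x$ for the translate of $a=a_0$, and put $\nabla a=a_1-a_0$ and $\tilde a=a-\nu(a)$. Set
$$W=V-\tau r,\quad \xi=W'(r_0),\quad \theta=\tilde p_0^2-T,\quad d=p_0-p_{-1},$$
$$\Theta=\tfrac12d^2-T=\tfrac12(\theta_0+\theta_{-1})-\tilde p_{-1}\tilde p_0 .$$

A function $\omega$ is *$i$-odd* if $\omega\circ\sigma_i=-\omega$. Let $\mathcal N_0$ be the span of all such functions in $\mathcal C$, and let
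$$\mathcal N=\mathcal N_0+A\mathcal N_0 .$$
These spaces do not depend on $\lambda$. Write $a\equiv b$ if $a-b\in\mathcal N_0$. This holds if $b$ is obtained from $a$ by a finite permutation of momenta.

Let $\langle\!\langle a,b\rangle\!\rangle=\sum_x\operatorname{Cov}(a,b_x)$. Let $\Pi$ be the orthogonal projection onto the span $\mathcal Q$ of the components of $\tilde u_0$. Elements of $\mathcal N$ are centred and orthogonal to $\mathcal Q$.

A basis of $\mathcal Q$ is $\tilde r,\ \tilde p,\ \varsigma=\tilde W+\theta/2$. For $a=c\cdot\tilde u$, put $j^a=c\cdot\tilde\jmath$ and $\mathsf Ja=\Pi j^a=c\cdot J\tilde u$. Then
$$j^{\tilde r}=-\tilde p_0,\qquad j^{\tilde p}=-\xi_1,\qquad j^\varsigma=-\tilde p_0\xi_1.\tag{2.1}$$
Write $\pi=\Pi\xi=c_1\tilde r+c_2\varsigma$. Integration by parts gives $\operatorname{Cov}(\pi,r)=\operatorname{Cov}(\xi,r)=T$.

**Lemma 2.1.** *If $\alpha\ne0$, then $\Pi\theta,\ \mathsf J\Pi\theta,\ \mathsf J^2\Pi\theta$ span $\mathcal Q$.*

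*Proof.* The vector $\Pi\theta=c\tilde r+c'\varsigma$ is nonzero and orthogonal to $\tilde r$. Hence $c'\neq0$, and $c\operatorname{Var}r=-c'\alpha\ne0$. By (2.1), $\mathsf J\Pi\theta=-c\tilde p$ and $\mathsf J^2\Pi\theta=c\pi$. Since $\pi$ is not orthogonal to $\tilde r$, it is linearly independent of $\Pi\theta$. ∎

### 2.2 A virial identity

For centred $b(r)\in\mathcal C$, define
$$F_b(r)=\beta\int_r^\infty b(z)e^{-\beta(W(z)-W(r))}dz=-\beta\int_{-\infty}^r b(z)e^{-\beta(W(z)-W(r))}dz .$$
This solves the Stein equation $\xi F_b-TF_b'=b$, so $\nu(b\phi)=T\nu(F_b\phi')$. For large $r$ and $z\ge r$ we have $W(z)-W(r)\ge cz^{q-1}(z-r)$, and similarly at $-\infty$. Hence $F_b\in\mathcal C$.

Let $F=F_b$ for $b=\xi-c_1\tilde r-c_2\tilde W$. Since $\xi-\pi=b-c_2\theta/2$ is orthogonal to $\mathcal Q$, the choices $\phi=r$ and $\phi=W$ give
$$\nu(F)=0,\qquad \nu(F')=c_2/2 .$$
Locally uniformly in $\lambda$,
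$$|F|+|\partial_\lambda F|\le C(1+|r|),\qquad |F'|\le C.\tag{2.2}$$
The first bound follows from the integral formula. For the second, $(b/\xi)'$ is bounded for large $|r|$. One integration by parts then gives $F=b/\xi+O(|r|^{1-q})$, and we use $TF'=\xi F-b$.

Put
$$\pi^\circ=\pi-\tfrac{c_2}4(\theta_0-\theta_{-1}),\qquad \Phi=\xi-\pi^\circ=\xi F-TF'-\tfrac{c_2}4(\theta_0+\theta_{-1}).$$

For a finitely supported probability $k$ on $\{1,2,\dots\}$, let $K(i)=\sum_{y\ge i}k(y)$ and
$$P=\tfrac12\sum_{i\ge1}K(i)(p_{i-1}-p_{-i}),\qquad P^\circ=P-\tfrac d2,\qquad \bar\xi=\tfrac12\sum_yk(y)(\xi_y+\xi_{-y}).$$
Then $P^\circ$ is $\sigma_0$-invariant and $AP=\bar\xi-\xi$. Thus, for any smooth $\phi(r_0)$,
$$A(\phi P)=\phi(\bar\xi-\xi)+\tfrac12\phi'd^2+\phi'dP^\circ ,\tag{2.3}$$
and the last term is $0$-odd. Taking $\phi=F$ gives the virial identity
$$\Phi+A(FP)=F\bar\xi+\widetilde{F'}\Theta-\tfrac{c_2}2\tilde p_{-1}\tilde p_0+F'dP^\circ.\tag{2.4}$$

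We also use the following summation by parts on the torus:
$$\sum_xa_xz_x=\sum_xa_x\sum_yk(y)z_{x+y}-\sum_iS_i(z_i-z_{i-1}),\qquad S_i=\sum_{y\ge1}K(y)a_{i-y}.\tag{2.5}$$
If $a_x$ depends only on the $r$ variables and on $p_{x-1}$, then $S_i$ is $\sigma_i$-invariant.

**Lemma 2.2.** *Every centred $a\in\mathcal C$ with $\Pi a=0$ lies in the $\langle\!\langle\cdot,\cdot\rangle\!\rangle$-closure $\overline{\mathcal N}$ of $\mathcal N$.*

*Proof.* The projection $\Pi$ vanishes on $\overline{\mathcal N}$ and is injective on $\operatorname{span}(\tilde r,\tilde p,\theta)$. So it suffices to show that every product of centred functions of distinct variables lies in $\overline{\mathcal N}+\operatorname{span}(\tilde r,\tilde p,\theta)$.

(i) Suppose $a=a'\phi(p_y)$ has at least two factors. Then $a\equiv a'\phi(p_z)$ for all large $z$. These functions are orthogonal for distinct large $z$, and their norms are bounded. Averaging over $z$ gives $a\in\overline{\mathcal N}$.

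(ii) Suppose $a=b(r_0)a'$ depends only on the $r$ variables. If $a'=1$, subtract a multiple of $\tilde r$ so that $\nu(br)=0$. Then $F_ba'$ is centred in all cases. Take $k$ uniform on $(m,2m]$ with $m$ large. We have $F_ba'P\in\mathcal N_0$, and $P$ is $\sigma_i$-invariant for $0<|i|\le m$. Hence
$$A(F_ba'P)\equiv F_ba'\bar\xi-a+F_b'a'\Theta .$$
The first term on the right has norm $O(m^{-1/2})$. By (i), the last is a multiple of $\theta$ modulo $\overline{\mathcal N}$.

(iii) Let $\mathrm H_k$ be the monic Hermite polynomials of variance $T$. For $k\ge3$, the function $\tilde r_0(\mathrm H_{k-1}(\tilde p_0)-\mathrm H_{k-1}(\tilde p_2))$ is in $\mathcal N_0$. Modulo terms covered by (i), its image under $A$ is
$$\tilde p_0\mathrm H_{k-1}(\tilde p_0)-T\mathrm H_{k-1}'(\tilde p_0)=\mathrm H_k(\tilde p_0).\qquad∎$$

### 2.3 The temperature gradient

For $f\in\mathcal C$, put $\mathfrak df=\sum_xD_0f_x$.

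**Proposition 2.3.** *For every $\delta>0$ there are $f\in\mathcal N$, a $0$-odd $\omega\in\mathcal C$, and $w\in\mathcal C$ such that*
$$Af=\omega+\nabla w,\qquad \langle\!\langle f,\tilde p_0\xi_1\rangle\!\rangle=T^2,$$
$$\|\omega\|_{L^2(\nu)}+\|\mathfrak df\|_{L^2(\nu)}+\|\Pi w-\Pi\theta\|_{L^2(\nu)}\le\delta .$$

*Proof.* In this proof $p$ stands for $\tilde p$. We construct a sequence, indexed by $m\to\infty$, for which the errors tend to zero weakly.

Call a sequence *diffuse* if it is a finite sum of terms
$$c\sum_xk_m(x)a_x\qquad\text{or}\qquad c\sum_{x,y}k_m(x,y)a_xb_y .$$
Here $a,b,c\in\mathcal C$ are fixed and $a,b$ are centred. The kernels are $O(1/m)$ and supported in $|x|,|y|=O(m)$. We require $k_m(x,y)=0$ whenever $a_x$ and $b_y$ share a variable.

The sums are bounded in $L^4$, because each index in a nonzero term of the fourth moment must be close to another. Their integral against a fixed local function is $O(1/m)$, because only $O(1)$ terms contribute. So diffuse sequences tend to zero weakly in $L^2$.

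Write $a\approx b$ if $a-b=\omega_m+\nabla w_m$, with $\omega_m$ diffuse and $0$-odd. Translating a function changes it by a gradient. Hence a sum of odd terms is $\approx0$ if it becomes diffuse when each $i$-odd term is translated by $-i$. Every use of $\approx$ below is of this kind. Note that $\Theta_i-\Theta_{i-1}$ is the sum of an $(i-1)$-odd and an $i$-odd local function of the momenta.

**The test function.** Take $k$ uniform on $\{1,\dots,m\}$ in $P$ and $\bar\xi$, and let $\bar p=m^{-1}\sum_{y=1}^mp_y$. Thus
$$p_0-\bar p=-\sum_{i=1}^mK(i)d_i .\tag{2.6}$$
Fix a continuous, even, compactly supported, piecewise linear function $\phi_*$ with integer nodes. Require $\phi_*=1$ on $[-3,3]$ and $\int\phi_*=0$. Put
$$\phi(y)=\phi_*\big((y+\tfrac12)/m\big),\qquad \dot\phi(y)=\phi(y-1)-\phi(y),\qquad U=\sum_y\phi(y)p_y .$$
Then $\sum_y\phi(y)=0$. The sequence $\dot\phi$ is odd, is $O(1/m)$, and vanishes for $|y|<3m$. Also
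$$AU=\sum_y\dot\phi(y)\xi_y,\qquad \nabla U=\sum_y\dot\phi(y)p_y=\sum_i\phi(i-1)d_i,\qquad D_iU=\dot\phi(i)d_i .$$

Let $\mathcal I$ be an interval of $m$ sites to the right of $\operatorname{supp}\phi$, at distance at least $2$ and at most $O(m)$. Let $\bar\Theta=m^{-1}\sum_{i\in\mathcal I}\Theta_i$. Define
$$B=F\bar\xi+\widetilde{F'}\bar\Theta,\qquad f_m=\pi^\circ U-FP\cdot AU+BU-\tfrac{c_2}2d^2\bar p .$$

**Step 1: $Af_m\approx0$.** Direct computation gives $A\pi^\circ=b_0-b_{-1}$, with $b=p_0(c_1+\frac{c_2}2(\xi_0+\xi_1))$. Since $\dot\phi$ is odd, $p_0\nabla U$ and $\xi_0AU$ are gradients. Therefore, up to a gradient,
$$A(\pi^\circ U)=-\tfrac{c_2}2(\xi_0+\xi_1)p_0\nabla U-\Phi\,AU.\tag{2.7}$$

In the first term, (2.6) lets us replace $p_0$ by $\bar p$ modulo $\approx$. Now
$$\bar p\,\nabla U=m^{-1}\sum_{y=1}^m\sum_i\phi(i-1)p_yd_i .$$
Each term with $i\notin\{y,y+1\}$ is $i$-odd. The other two add up to
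$$p_y(d_y+d_{y+1})=p_{y+1}d_y+p_{y-1}d_{y+1},$$
which is again a sum of odd terms. So the first term of (2.7) is $\approx0$.

Next, let $\Omega=\sum_y\phi(y)\xi_y$, so that $AU=\nabla\Omega$. Using (2.6) and then summation by parts,
$$p_{-1}p_0AU\approx p_{-1}\bar p\,\nabla\Omega\approx-\frac{\Omega_1}m\sum_{y=1}^m(p_{-1}d_{y+1}+p_{y+1}d_0)\approx0 .$$
We also have $F'dP^\circ AU\approx0$. Telescoping gives $\widetilde{F'}(\Theta-\bar\Theta)AU\approx0$. Multiplying (2.4) by $AU$ therefore yields
$$\Phi\,AU\approx-A(FP)\,AU+B\,AU.\tag{2.8}$$

Furthermore,
$$FP\cdot A^2U=FP\sum_i\dot\phi(i)V''(r_i)d_i\approx0,$$
$$U\,AB=U\Big[(F'\bar\xi+F''\bar\Theta)d_0+\frac F{2m}\sum_{1\le|i|\le m}V''(r_i)d_i+\frac{\widetilde{F'}}m\sum_{i\in\mathcal I}(\xi_{i+1}-2\xi_i+\xi_{i-1})d_i\Big]\approx0 .$$
Here $P$, respectively $U$, is invariant under every exchange $\sigma_i$ that occurs. So (2.8) becomes $\Phi\,AU\approx A(BU-FP\cdot AU)$. By (2.7), the first three terms of $f_m$ together have image $\approx0$.

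For the fourth term,
$$A(\tfrac12d^2\bar p)=(\xi_1-2\xi_0+\xi_{-1})d\,\bar p+(\Theta+T)\frac{\xi_{m+1}-\xi_1}m\approx\frac{\xi_{m+1}(\Theta_0-\Theta_m)}m\approx0 .$$
Thus $Af_m=\omega_m+\nabla w_m$ with $\omega_m\rightharpoonup0$.

**Step 2: $\mathfrak df_m\rightharpoonup0$.** The function $\mathfrak df$ is the sum over $i$ of the translates of $D_if$ by $-i$. In particular,
$$\mathfrak d(\pi^\circ U)=d\sum_i\dot\phi(i)\pi^\circ_{-i}+\tfrac{c_2}4(\theta_0-\theta_{-1})(U_{-1}-U_1),$$
which is diffuse.

Each $mD_i\bar\Theta$ is a translate of one of finitely many fixed local functions. So the terms $\widetilde{F'}U\,D_i\bar\Theta$ also give a diffuse contribution. The $L^2$ norms of all remaining terms add up to $O(m^{-1/2})$, because $AU$, $B$ and $\bar p$ are $O(m^{-1/2})$ in $L^4$.

**Step 3: $f_m\in\mathcal N$.** The coefficients of $P$ sum to zero, and so do those of $U$. Hence $FP\cdot AU\equiv0$, $BU\equiv0$, and
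$$f_m\equiv\tfrac{c_2}2\big(p_0^3-p_0^2p_1-d^2p_1\big).$$
The function $a=r_0d\,(p_0+p_{-1}-2p_1)$ is $0$-odd, and
$$Aa\equiv d^2(p_0+p_{-1}-2p_1)\equiv2\big(p_0^3-p_0^2p_1-d^2p_1\big).$$

**Step 4: identification of $\Pi w_m$.** By Step 3, $\langle\!\langle f_m,p\rangle\!\rangle=0$. Since $f_m$ changes sign under $p\mapsto-p$, also $\langle\!\langle f_m,\xi\rangle\!\rangle=0$.

Only $\pi^\circ U$ correlates with translates of $p_0\xi_1$; every other term leaves an unmatched centred factor. Thus
$$\langle\!\langle f_m,p_0\xi_1\rangle\!\rangle=T\|\pi\|^2>0 .$$
Now apply $\sum_xx\operatorname{Cov}(\cdot,u_x)$ to $Af_m=\omega_m+\nabla w_m$. Only $x=-1$ can contribute for $\omega_m$, and that term tends to zero. Using the antisymmetry of $A$, we get
$$\langle\!\langle w_m,u\rangle\!\rangle=-\langle\!\langle f_m,j\rangle\!\rangle+o(1)=(0,0,T\|\pi\|^2)+o(1).$$
On the other hand, $\langle\!\langle\theta,u\rangle\!\rangle=(0,0,T^2)$.

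Multiply $f_m$ by $T/\|\pi\|^2$. By Mazur's lemma, convex combinations of the pairs $(\omega_m,\mathfrak df_m)$, with arbitrarily large indices, are arbitrarily small in $L^2$. The corresponding combinations of $f_m$ prove the proposition. ∎

**Proof of Theorem 2.** Let $g=(z-A-\gamma S)^{-1}I$. Then
$$nT^2\mathcal K_n(z)=z\|g\|^2+\tfrac\gamma2\sum_i\|D_ig\|^2 .$$
Take $f$ from Proposition 2.3 and put $\mathbf f=\sum_xf_x$, so that $A\mathbf f=\sum_i\omega_i$. For large $n$,
$$nT^2=(I,\mathbf f)=z(g,\mathbf f)+\tfrac12\sum_i(D_ig,\ \gamma D_i\mathbf f-\omega_i).$$
Cauchy–Schwarz gives $1\le C\,\mathcal K_n(z)\,(z\langle\!\langle f,f\rangle\!\rangle+\delta^2)$, with $C=C(T,\gamma)$. Let $n\to\infty$, then $z\to0$, then $\delta\to0$. ∎

## 3. Conditioned path measures

### 3.1 Reduction of Theorem 1

From now on, $\ell=\sqrt n$. For a solution $H$ of the adjoint equation
$$\partial_tH+J^{\mathsf T}\partial_XH=0,\tag{3.1}$$
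put
$$\Delta_t(H)=\ell\big(Y^n_t(H_t)-Y^n_0(H_0)\big)=\ell\,(Y_t^n-\mathcal U_tY^n_0)(H_t).$$

We have $\bar\jmath=\nabla_\lambda(\lambda_1\lambda_2/\lambda_3)$, so the matrix $J\operatorname{Cov}(u)$ is symmetric. It follows that (3.1) is symmetrizable, hence well posed in all Sobolev spaces in both time directions. It also follows that $\lambda$ itself solves (3.1), and that the total thermodynamic entropy is constant in time.

Identify $\mu_t$ with its Lebesgue density. The last two facts give
$$\Xi_t:=\log\mu_0(\eta_0)-\log\mu_t(\eta_t)=-\Delta_t(\lambda)+O(1).$$
The dynamics preserves Lebesgue measure. Hence, for $B\ge0$,
$$\mathbb E\big[e^{-\Xi_t}B(\eta_t)\big]=\mu_t(B).\tag{3.2}$$

Fix a large constant $C_0$. Consider times $t_n\le t_*$ and probability measures $Q=Q_n$ on paths, possibly along a subsequence. Call them *admissible* if

- $Q\le e^{\kappa_n}\mathbb P$, with $1\le\kappa_n=o(\ell)$;
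- $Q$-almost surely, $\sum_xe_x\le C_0n$ and $\sup_{s\le t_n}\Xi_s\le\ell$.

Decreasing $t_n$ preserves admissibility.

**Proposition 3.1.** *For every admissible sequence, and all solutions $H_n$ of (3.1) bounded in $C^2$, we have $E_Q\Delta_{t_n}(H_n)=o(\ell)$.*

**Proof of Theorem 1, given Proposition 3.1.** Divide $[0,t_*]$ into $n^{10}$ equal intervals. Let $\Omega_n$ be the event that $\sum_xe_x\le C_0n$ and that each interval contains at most $\ell/\log n$ exchanges. Then $\mathbb P(\Omega_n^c)\le e^{-\ell}$.

On $\Omega_n$, an exchange changes $\Delta(H)$ by $O(\|H\|_{C^1})$. So on each interval, $\Xi$ oscillates by $o(\ell)$, and $Y_t^n-\mathcal U_tY_0^n$ oscillates by $o(1)$ in $H^{-4}$.

Let $\mathcal G_t=\Omega_n\cap\{\sup_{s\le t}\Xi_s\le\ell\}$. For every $\varepsilon>0$ there is $c>0$ such that, for large $n$,
$$\mathbb P\big(\mathcal G_t\cap\{\Delta_t(H)>\varepsilon\ell\}\big)\le e^{-c\ell}\qquad\text{for all }t\text{ and all }\|H\|_{C^2}\le1.\tag{3.3}$$
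Otherwise some sequence of these events would have probability at least $e^{-o(\ell)}$. Conditioning on them would contradict Proposition 3.1.

Suppose $\Omega_n$ holds and $\Xi$ exceeds $\ell$. At the last grid time $t$ before this first happens, $\mathcal G_t$ holds and $\Xi_t\ge\ell/2$. Apply (3.3) with a multiple of $-\lambda$ and take a union bound. This gives $\mathbb P(\mathcal G_{t_*}^c)\le e^{-c\ell}$.

The solution of (3.1) equal at time $t$ to a Fourier mode of frequency $k$ has $C^2$ norm $O((1+|k|)^3)$ and supremum $O(1+|k|)$. Apply (3.3) at all grid times and all $|k|\le n$. Outside an event of probability $e^{-c\ell}$, the corresponding Fourier coefficients of $Y^n_t-\mathcal U_tY_0^n$ are $O(\varepsilon(1+|k|)^3)$. On $\Omega_n$, the remaining coefficients are $O(\ell|k|)$. This proves (1.1).

The supremum in (1.1) is at most $C\sum_xe_x$, so it tends to zero in every $L^p$. The central limit theorem for $\mu_0$ then gives assertion 1. By (3.2) and the variational formula for entropy, $\operatorname{Ent}(\operatorname{Law}(\eta_t)|\mu_t)\le\mathbb E\,\Xi_t$. This is $o(\ell)$ by assertion 1. Assertion 3 follows from (1.1) and the entropy inequality. ∎

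### 3.2 Conventions

In the rest of the paper we fix an admissible sequence. Put
$$h(s)=E_Q\Xi_s+2\kappa_n,\qquad \bar h=\int_0^{t_n}h(s)\,ds,\qquad \langle a\rangle=E_Q\int_0^{t_n}\sum_xa_x(s,\eta_s)\,ds .$$
By (3.2) and the entropy inequality, $\kappa_n\le h(s)\le2\ell$ for $s\le t_n$.

We write $\lesssim$ for a bound up to a constant, and $\prec$ or $O_\prec$ for a bound up to a power of $\log n$. Errors smaller than every power of $n$ are *negligible* and are omitted.

Call a configuration *regular* if each interval of at most $\ell$ sites has energy at most $C_0\ell$. For large $C_0$, irregular configurations have $\mu_s$-probability at most $e^{-3\ell}$. By (3.2), their $Q$-probability at any time $s\le t_n$ is at most $e^{-\ell}$. Likewise, the $Q$-expected number of exchanges from irregular configurations is $O(n^2e^{-\ell})$.

Every function used below is bounded by a power of $n$ on $\{\sum_xe_x\le C_0n\}$. We may therefore state **all pointwise bounds for regular configurations only**.

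Write $\mathbf e_x$ for the energy in a fixed neighbourhood of $x$. Then
$$\mathbf e_x\lesssim\ell,\qquad |V'|\lesssim\mathbf e^{3/4},\qquad |j|\lesssim\mathbf e^{5/4},\qquad |Aj|\lesssim\mathbf e^{3/2}.$$

Let $\mathcal A$ be defined like $\mathcal C$, but allowing smooth dependence on $(s,X)$, with all derivatives polynomially bounded. Let $\mathcal A_0$ consist of the elements centred under $\nu_{\lambda(s,X)}$ for every $(s,X)$. For $a\in\mathcal A$, the function $a_x$ is the translate evaluated at $X=x/n$. The constructions of Section 2 are applied with $(s,X)$ frozen. For $a\in\mathcal A_0$, we have $\mu_s(a_x)=O(1/n)$.

Finally, put $\mathcal D=A+n^{-1}\partial_s$.

### 3.3 Basic inequalities

**Lemma 3.2.** *(a) For $s\le t_n$, $E_QB(\eta_s)\le h(s)+\log\mu_s(e^B)$. If $B_x$ depends only on sites within distance $N\ge1$ of $x$, then*
$$E_Q\sum_xB_x(\eta_s)\le CNh(s)+\sum_x\log\mu_s(e^{B_x}).\tag{3.4}$$

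*(b) If each $\omega_i(s,\cdot)$ is $i$-odd, then*
$$|\langle\omega\rangle|\le\Big(\frac{h(t_n)\langle\omega^2\rangle}{\gamma n}\Big)^{1/2}\lesssim n^{-1/4}\langle\omega^2\rangle^{1/2}.\tag{3.5}$$

*(c) For a $C^1$ function $G(s,\eta)$, write $DG=(D_iG)_i$. Then*
$$\Big|E_Q\Big[G(t_n,\eta_{t_n})-G(0,\eta_0)-n\int_0^{t_n}\mathcal DG\Big]\Big|\lesssim n^{3/4}\langle(DG)^2\rangle^{1/2}+\ell\sup|D_iG|.\tag{3.6}$$
*In particular, if $|D_iG|\prec\ell$, then*
$$\Big|E_Q\int_0^{t_n}\mathcal DG\Big|\lesssim n^{-1/4}\langle(DG)^2\rangle^{1/2}+n^{-1}\sup_sE_Q|G|+O_\prec(1).\tag{3.7}$$

*Proof.* We repeatedly use $E_QB\le\kappa_n+\log\mathbb Ee^B$ for path functionals $B$.

(a) Apply this to $B(\eta_s)-\Xi_s$ and use (3.2). For (3.4), split the sites into $O(N)$ classes on which the $B_x$ are independent.

(b) We may set $\omega_i=0$ when the total energy exceeds $C_0n$. For $g\in L^2(d\eta)$, oddness gives
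$$\Big|\int\omega_ig^2d\eta\Big|\le\|D_ig\|\,\|\omega_ig\| .$$
For real $z$, put $\mathcal W_s=\sum_i\big(z\omega_i-z^2\omega_i^2/(2\gamma n)\big)$. The preceding bound shows that $\mathcal W_s+\gamma nS\le0$ on $L^2(d\eta)$.

Since $A$ is skew-adjoint, the Feynman–Kac propagator of $nA+\gamma nS+\mathcal W_s$ is a contraction. Testing it between $\sqrt{\mu_0}$ and $\sqrt{\mu_{t_n}}$ gives
$$\mathbb E\exp\Big(\int_0^{t_n}\mathcal W_s\,ds-\tfrac12\Xi_{t_n}\Big)\le1 .$$
Hence $z\langle\omega\rangle\le z^2\langle\omega^2\rangle/(2\gamma n)+h(t_n)/2$. Optimize in $z$.

(c) The expression in brackets is the sum of the jumps of $G$. Discard jumps from irregular configurations. The compensator has expectation $\gamma n\langle DG\rangle$, which is bounded by (b).

Let $M$ be the remaining martingale. If $|z|\sup|D_iG|\le1$, then $\exp\big(zM-z^2\gamma n\int\sum_i(D_iG)^2\big)$ is a $\mathbb P$-supermartingale. Therefore
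$$|E_QM|\lesssim\big(\kappa_nn\langle(DG)^2\rangle\big)^{1/2}+\kappa_n\sup|D_iG| .\qquad∎$$

Apply (3.4) to a small multiple of $e\mathbf 1\{e>\log^2n\}$, and use $e_x\lesssim\ell$. For every $k\ge1$ this gives
$$E_Q\sum_xe_x^k\mathbf 1\{e_x>\log^2n\}\lesssim\ell^k,\qquad\text{and hence}\qquad \langle\mathbf e^2\rangle\prec n.\tag{3.8}$$

Now take $G=\sum_xH_x\cdot\tilde u_x$ in (3.6), where $H$ solves (3.1) and is bounded in $C^2$. We have $|D_iG|\lesssim\mathbf e_i/n$, so the right side is $\prec n^{1/4}$. The Euler equations and (3.1) give
$$n\mathcal DG=\sum_x\partial_XH_x\cdot(\tilde\jmath-J\tilde u)_x+O\Big(1+n^{-1}\sum_x|j_x|\Big).$$
Here $\tilde\jmath-J\tilde u=-\big(0,\ \xi_1-\pi,\ \tilde p_0\xi_1+v(\xi_1-\pi)\big)$. Moreover, $\xi_1-\pi-\Phi$ is the gradient of a function that is $O(\mathbf e)$. Thus
$$E_Q\Delta_{t_n}(H)=-\big\langle(\partial_XH_2+v\partial_XH_3)\Phi\big\rangle-\big\langle(\partial_XH_3)\,\tilde p_0\xi_1\big\rangle+o(\ell).\tag{3.9}$$
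For $H=\lambda$, the two coefficients are $\beta\partial_Xv$ and $-\partial_X\beta$.

## 4. Reduction to products of block averages

Fix $\varepsilon\in(0,1)$ and put $L=\varepsilon\ell$. Let $g=g_n(s,X)$ be bounded in $C^1$. Constants in this section do not depend on $\varepsilon$ or on the admissible sequence.

Fix a smooth probability density $\varphi_*$ with compact support in $(0,1)$. Put $\varphi=\varepsilon^{-1}\varphi_*(\cdot/\varepsilon)$ and $\hat\varphi=\varphi(\cdot-3\varepsilon)$. Let $\rho,\hat\rho$ be the probabilities on $\mathbb Z$ proportional to $\varphi(y/\ell)$ and $\hat\varphi(y/\ell)$.

We consider five families of the form
$$\mathcal B_x=\Big[\sum_y\rho(y)(ga)_{x+y}\Big]\Big[\sum_y\hat\rho(y)b_{x+y}\Big].\tag{4.1}$$
Four correspond to
$$(a,b)=(F,\xi),\quad(\widetilde{F'},\theta),\quad(F'\tilde p_{-1},\tilde p),\quad(\xi_1,\tilde p).$$
For $(\xi_1,\tilde p)$, we replace the first bracket by zero when its modulus exceeds $1$. The fifth family is $(F,\xi)$ with $\rho$ and $\hat\rho$ interchanged.

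**Proposition 4.1.** *Each family satisfies $\mu_s(\mathcal B_x)=0$ and $\mu_s(e^{cL|\mathcal B_x|})\le2$. Moreover,*
$$|\langle g\Phi\rangle|+|\langle g\tilde p_0\xi_1\rangle|\lesssim\sum_{\mathcal B}|\langle\mathcal B\rangle|+\bar h+\big(h(t_n)\bar h\big)^{1/2}+\varepsilon^{1/4}\ell+o(\ell).\tag{4.2}$$

*Proof.* **Static bounds.** Let $\bar e_x$ be the average energy in $[x-7L,x+7L]$. For $a\in\mathcal A_0$ with $|a|\lesssim\mathbf e$, let $L\mathfrak m_x$ be the largest modulus of a sum of the $a_y$ over a subinterval of $[x-6L,x+6L]$. By summation by parts, $\mathfrak m_x$ controls all the weighted averages of $a$ used here.

Bernstein's maximal inequality gives
$$\mu_s(\mathfrak m_x>z)\le Ce^{-cL\min(z,z^2)}.$$
Also $\mu_s(\bar e_x>z)\le e^{-cLz}$ for $z\ge M_0$, with $M_0$ a large constant. Hence any function bounded by $C\min(\mathfrak m_x^2,\bar e_x)$ has a bounded exponential moment at scale $1/L$.

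This applies to $\mathcal B_x$, with $\mathfrak m$ the maximum over its two factors; the bound $|\mathcal B_x|\lesssim\bar e_x$ follows from (2.2) and Jensen's inequality. The two brackets in (4.1) are independent, and the second is centred. This proves the first assertion.

By (3.4), for any fixed $c>0$ we also get
$$E_Q\sum_x\min(\mathfrak m_x^2,\bar e_x)\lesssim h(s)+\frac nL,\qquad E_Q\sum_x\big(\bar e_x\mathbf 1_{\bar e_x>M_0}+\mathfrak m_x\mathbf 1_{\mathfrak m_x>c}\big)\lesssim h(s).\tag{4.3}$$

Take $k(y)=\sum_z\rho(z)\hat\rho(z+y)$, which is supported in $(2L,4L)$. Suppose $|a|\lesssim\mathbf e^{3/4}$, and form $S_i$ from $ga$ as in (2.5). Regularity gives $\mathfrak m_x\lesssim\bar e_x^{3/4}\lesssim\varepsilon^{-3/4}$. Splitting according to whether $\bar e_x\le M_0$ gives
$$\langle d^2S^2\rangle\lesssim L^2\langle\bar e\,\mathfrak m^2\rangle\lesssim L^2\big(\ell+n/L+\varepsilon^{-3/2}\ell\big)\lesssim\varepsilon^{1/2}\ell^3.\tag{4.4}$$
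The same bound holds with $P^\circ$ in place of $S$, since centring the momenta changes $P^\circ$ by $O(1)$. By (3.5), an odd family satisfying (4.4) contributes $O(\varepsilon^{1/4}\ell)$.

**The virial identity.** Apply (3.7) to $G=\sum_x(gFP)_x$. By (2.2),
$$|G|+|\partial_sG|\lesssim nL,\qquad |D_iG|\lesssim\mathbf e_i+\bar e_i .$$
So $\langle gA(FP)\rangle=O(L)+o(\ell)$.

In (2.4), the term $F'dP^\circ$ is covered by (4.4). The term $F\bar\xi$ gives the two families with $(a,b)=(F,\xi)$. The other terms equal
$$\widetilde{F'}\theta_0-F'\tilde p_{-1}\tilde p_0-\tfrac12\widetilde{F'}(\theta_0-\theta_{-1}).$$
The last of these is odd and contributes $O_\prec(n^{1/4})$. It remains to treat $(F'\tilde p_{-1})\tilde p_0$, $\xi_1\tilde p_0$ and $\widetilde{F'}\theta_0$.

**Averaging a momentum.** In the first two products, use (2.5) with $z=p$. Variation of the parameters costs $O(L)$, and the odd terms satisfy (4.4). We obtain (4.1), but without the cutoff for $(\xi_1,\tilde p)$.

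The part removed by that cutoff is $\sum_ya'_y\tilde p_y$, where $a'$ depends only on the $r$ variables. By (4.3), $\langle|a'|\rangle\lesssim\bar h$. The sum of $|a'_y|$ over any interval of length $\ell$ is $O(\ell)$.

Apply (2.5) to $a'$, now with $k$ uniform on $\{1,\dots,\lfloor\ell\rfloor\}$. Momentum averages at this scale are bounded, so the averaged term contributes $O(\bar h)$. For the odd term,
$$\sum_id_i^2S_i^2\lesssim\ell\sum_id_i^2\sum_{i-\ell\le y<i}|a'_y|\lesssim\ell^2\sum_y|a'_y| .$$
By (3.5), it contributes $O((h(t_n)\bar h)^{1/2})$.

**Averaging $\theta$.** Write $\theta=p^2-2vp+v^2-T$. The linear part is treated as before. For $z_i=p_i^2$, we must bound $\langle S_i(z_i-z_{i-1})\rangle$, where $S$ is formed from $g\widetilde{F'}$. This $S$ depends only on the $r$ variables, and satisfies $|S_i|\lesssim L$ and $|S_{i+1}-S_i|\le C$.

Put $s_i=(|S_i|+C)/\ell$. Then $s_i\lesssim\varepsilon$, and (4.3) gives $\langle s^2\rangle\lesssim\varepsilon\ell$.

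Let $[\cdot]$ denote clipping to $[-\ell,\ell]$. The function $\omega_i=[S_iz_i]-[S_iz_{i-1}]$ is $i$-odd. Summation by parts gives
$$\Big|\sum_i\big(S_i(z_i-z_{i-1})-\omega_i\big)\Big|\lesssim\sum_iz_i\mathbf 1_{s_iz_i>1},$$
and clearly $\sum_i\omega_i^2\lesssim\ell^2\sum_i\min(s_iz_i,1)^2$.

Suppose $B_i\ge0$ depends only on $z_i$ and the $r$ variables, with $B_i\lesssim\delta z_i$ and $B_i\lesssim s_i^2(1+z_i^3)$. Conditionally on $r$, the $B_i$ are independent under $\mu_s$, and
$$\mu_s(e^{cB_i/\delta}\mid r)\le e^{Cs_i^2/\delta}.$$
Lemma 3.2(a), applied to $\delta^{-1}\sum_i(cB_i-Cs_i^2)$, gives $\langle B\rangle\lesssim\delta\bar h+\langle s^2\rangle$.

With $\delta=1$, we obtain $\langle z\mathbf 1_{sz>1}\rangle\lesssim\bar h+\varepsilon\ell$. With $\delta=\varepsilon$ and $B=\min(sz,1)^2$, we obtain $\langle\omega^2\rangle\lesssim\varepsilon\ell^3$. Now (3.5) completes the proof. ∎

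## 5. Large values are rare

The functions in Proposition 2.3 grow faster than the energy, so we must truncate them. Section 6 requires truncation errors $o(n^{1/4})$, which (3.8) does not provide. In this section we improve (3.8) using the dynamics.

### 5.1 A slowly varying cutoff

From now on $m=\lfloor n^{2/7}\rfloor$, so that $\ell\le m^2$. Put $z_*=(\ell/m)^{1/2}$. Choose a smooth $\varrho\ge0$ such that

- $\varrho=1$ on $[-3,3]$, and $\varrho$ is supported in $[-2z_*,2z_*]$;
- $\varrho(z)\gtrsim(1+|z|)^{-2}$ for $|z|\le z_*$;
- $|\varrho^{(k)}(z)|\lesssim(1+|z|)^{-2-k}$ for $k=0,1$.

Define
$$E_x=m^{-1}\sum_y\varrho(y/m)e_{x+y},\qquad \mathsf w(y)=(1+|y|/m)^{-2}\mathbf 1_{|y|\le3mz_*}.$$
Regularity gives $\sum_y\mathsf w(y)\mathbf e_{x+y}\lesssim mE_x$. The increments of $\varrho(y/m)$ are $O(m^{-1}\mathsf w^{3/2})$. For $1\le k\le3/2$,
$$\sum_y\mathsf w(y)^{3/2}\mathbf e_{x+y}^k\lesssim(mE_x)^k.$$

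Let $\chi:\mathbb R\to(0,1]$ be smooth, equal to $1$ on $(-\infty,0]$ and to $e^{-z}$ on $[1,\infty)$. Put $\chi_x=\chi(E_x-M)$, with $M$ a large constant. Terms containing $\chi_x$ are negligible unless $E_x\le\log^2n$. The preceding bounds and $Au_x=j_{x-1}-j_x$ therefore give
$$\begin{gathered}\chi_x\sum_y\mathsf w(y)\mathbf e_{x+y}\prec m\chi_x,\qquad|\nabla\chi|\prec m^{-1}\chi,\qquad|A\chi|\prec m^{-3/4}\chi,\qquad|A^2\chi|\prec m^{-1/2}\chi,\\ |D_i\chi_x|\prec m^{-2}\mathsf w(i-x)\mathbf e_i\chi_x,\qquad|D_iA\chi_x|\prec m^{-7/4}\mathsf w(i-x)\mathbf e_i\chi_x.\end{gathered}\tag{5.1}$$
In particular, $\sum_i|D_i\chi_x|\prec\chi_x/m$. The functions $\chi_x,A\chi_x,A^2\chi_x$ depend only on sites within distance $\ell$ of $x$. They are $\sigma_i$-invariant for $|i-x|\le2m$.

Partition the torus into blocks $\mathcal I$ of length between $m$ and $2m$. For large $M$,
$$\sum_x(E_x-M+1)_+\lesssim\sum_{\mathcal I}\Big(\sum_{y\in\mathcal I}(e_y-M_0)\Big)_+ .$$
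Lemma 3.2(a) bounds the expectation of the right side by $Ch(s)$. Hence
$$\langle\mathbf 1_{\chi<1}\rangle\lesssim\ell,\qquad\langle|\nabla\chi|\rangle\prec\ell/m\lesssim n^{3/14}.\tag{5.2}$$

**Lemma 5.1.** *There is a fixed power $R$ of $\log n$, with $R\ge\log^2n$, such that*
$$\langle\chi\,p^2\mathbf 1_{|p|>R}\rangle+\langle\chi\,\mathbf 1_{|r|>R}\rangle\prec n^{3/14}.$$

*Proof.* Let $\Lambda=\log^2n$. For $R\ge\Lambda$, put $\iota_R(z)=\chi(\Lambda(1-z^2/R^2))$. This equals $1$ for $|z|\ge R$ and is negligible for $|z|\le R/2$. It satisfies $|\iota_R'|\lesssim(\Lambda/R)\iota_R$. In each step below, the logarithmic factors do not depend on the value of $R$ being chosen.

**Momenta.** Let $\phi(p)=p\,\iota_R(p)$ and $N_1=\langle\chi\,p\,\phi(p)\rangle$. Then
$$\langle\chi(|\phi|+|\phi'|)\rangle\prec N_1/R,\qquad\langle\chi(\phi^2+\phi'^2)\rangle\prec N_1 .$$
For $G=\sum_x\chi_x\phi(p_x)r_x$, we have
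$$N_1=E_Q\!\int_0^{t_n}\! AG+\langle\chi\phi(p_0)p_{-1}\rangle-\langle\chi\phi'(p_0)(\xi_1-\xi_0)r_0\rangle-\langle\phi(p_0)r_0A\chi\rangle.\tag{5.3}$$

In the presence of $\chi$ we have $|r_0|\prec m^{1/2}$. So the last term is $\prec N_1/R$.

In $\langle(DG)^2\rangle$, exchanges acting on $\phi$ contribute $O_\prec(mN_1)$. By Cauchy–Schwarz and (5.1), those acting on $\chi$ contribute $O_\prec(\ell m^{-1}N_1)$. Also $|G|\lesssim n$ and $|D_iG|\prec\mathbf e_i$. By (3.7), the first term of (5.3) is $\prec n^{-1/4}mN_1^{1/2}+1$.

The two middle terms have the form $\langle a\chi z\rangle$, with $|a|\lesssim\mathbf e$ and $z=\phi(p)$ or $\phi'(p)$. Apply (2.5) to the sequence $\chi_xz_x$, with $k$ uniform on $\{1,\dots,m\}$. By (5.1), $\chi_i|S_i|\prec m\chi_i$.

The averaged term and the term $S_i(\chi_i-\chi_{i-1})z_{i-1}$ each contribute $O_\prec(\langle\chi|z|\rangle)$. The remaining term $S_i\chi_i(z_i-z_{i-1})$ is $i$-odd, so (3.5) applies. Altogether,
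$$N_1\prec N_1/R+n^{-1/4}mN_1^{1/2}+1 .$$
Choose $R=R_1$ to be a large power of $\log n$. Then $N_1\prec m^2n^{-1/2}\le n^{1/14}$.

**Stretches.** Now let $\phi(r)=\iota_R(r)\,r/\sqrt{1+r^2}$, $N_2=\langle\chi\,\iota_R(r)\rangle$ and $N=N_1+N_2$. Then
$$|\phi|+|\phi'|\lesssim\iota_R,\qquad\phi V'\gtrsim R\,\iota_R,\qquad\langle\chi\,\iota_R(r)\,d^2\rangle\lesssim R_1^2N_2+N_1\prec N .$$
Take $k$ uniform on $\{1,\dots,m\}$ and $G=\sum_xG_x$, where $G_x=\chi_x\phi(r_x)P_x$. In the presence of $\chi$, we have $|P|\prec m$, and the average of $|V'|$ in (2.3) is $\prec1$. So (2.3) and (3.5) give
$$RN_2\prec N+n^{-1/4}mN^{1/2}+\Big|E_Q\!\int_0^{t_n}\!AG\Big|+|\langle\phi P\,A\chi\rangle| .$$

By (5.1), $\sum_i(D_iG_x)^2\prec\chi_x\iota_R(r_x)(1+d_x^2)$. Hence $\langle(DG)^2\rangle\prec\ell N\le m^2N$. Also $|D_iG|\prec\mathbf e_i$, and (3.8) gives $E_Q|G|\prec m\ell\le n$. By (3.7), the third term is $\prec n^{-1/4}mN^{1/2}+1$.

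For the last term, write $P=\sum_{|i|<m}c(i)d_i$ with $|c(i)|\le m$. That term is then $|\langle\omega\rangle|$, for the odd family
$$\omega_i=d_i\sum_{|x-i|<m}c(i-x)\phi(r_x)A\chi_x .$$
Cauchy–Schwarz and (5.1) give $\langle\omega^2\rangle\prec m^{5/2}N_2$. Therefore
$$RN_2\prec N+n^{-1/4}m^{5/4}N^{1/2}+1 .$$
Choose $R\ge R_1$ to be a large power of $\log n$. Then $N_2\prec m^{5/2}n^{-1/2}\le n^{3/14}$. ∎

### 5.2 Calculus with truncated functions

Fix $R$ from Lemma 5.1. Call $y$ a *defect* if $\max(|p_y|,|r_y|)>R$. Let $\zeta$ be a smooth cutoff, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. For $a\in\mathcal A$, put
$$a^R=a\prod_{y=-N}^N\zeta(p_y/R)\prod_{y=-N}^{N+1}\zeta(r_y/R),$$
where $N$ is fixed and large enough to cover the local functions under consideration. Then $|a^R|\prec1$, and truncation preserves oddness.

Both ends of the box are $r$ variables. So the only untruncated variables in $A(a^R)$ are two momenta, and they occur linearly. Lemma 5.1 therefore gives
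$$\langle\chi\,|A(a^R)-(Aa)^R|\rangle\prec n^{3/14}.\tag{5.4}$$
Changing or shifting the box produces an error of the same size.

Call a smooth family $\Psi_x(s,\eta)$ a *multiplier of size* $B\in[1,\ell]$ if $|\Psi_x|\prec B\chi_x$ and $D_i\Psi_x=0$ for $|i-x|\le m$. Put $\Psi^*_i=\sum_x|D_i\Psi_x|$. Let $\mathcal N^\sharp$ consist of finite linear combinations of elements of $\mathcal N$ with coefficients smooth in $(s,X)$.

**Lemma 5.2.** *Suppose $\Psi$ and $\mathcal D\Psi$ are multipliers of size $B$, and $\Psi^*\prec\ell$.*

*(a) For $a\in\mathcal A$ and $G=\sum_xa_x^R\Psi_x$,*
$$|\langle(Aa)^R\Psi\rangle+\langle a^R\mathcal D\Psi\rangle|\le Cn^{-1/4}\langle(DG)^2\rangle^{1/2}+O_\prec(Bn^{3/14}),$$
*where $C$ does not depend on $a$.*

*(b) For $a\in\mathcal N^\sharp$,*
$$|\langle a^R\Psi\rangle|\prec n^{-1/4}\big\langle\Psi^2+(\mathcal D\Psi)^2+(\Psi^*)^2\big\rangle^{1/2}+Bn^{3/14}.$$

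*Proof.* For each $i$ and $x$, one of $a^R_x$ and $\Psi_x$ is $\sigma_i$-invariant. Hence
$$D_iG=\sum_x(D_ia^R_x)\Psi_x+O_\prec(\Psi_i^*).\tag{5.5}$$
Part (a) follows from (3.7) and (5.4).

For (b), write $a=a'+Aa''$, where $a'$ and $a''$ are sums of odd functions. Apply (3.5) to $a'^R\Psi$ and to $a''^R\mathcal D\Psi$. Then apply (a) and (5.5) to $a''$. ∎

## 6. Correlations on the scale $\sqrt n$

### 6.1 The limiting field

For $a\in\mathcal A_0$ and $\varphi\in C_c^\infty(\mathbb R)$, put
$$Z_x(a,\varphi)=\ell^{-1/2}\sum_y\varphi(y/\ell)a_{x+y},\qquad\|a\|_*^2=\sup_{s,X}\langle\!\langle a,a\rangle\!\rangle .$$
Regard these as random variables, together with $s$ and $X=x/n$, under the finite measure $n^{-1}\langle\cdot\rangle$.

By (3.8), the expected number of defects is $O(\ell/R^2)$. So $Z(a,\varphi)=Z(a^R,\varphi)$ outside a set of measure $o(1)$.

Bernstein's inequality and $|Z(a^R,\varphi)|\prec\ell^{1/2}$ give $\mu_s\exp(c|Z(a^R,\varphi)|^{3/2})\le C$. By (3.4), $Z(a^R,\varphi)$ is bounded in $L^{3/2}$. In particular, it is tight and uniformly integrable.

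Fix a free ultrafilter on the values of $n$, and take all limits along it. Each finite family then has a limit law, and these laws are consistent. They define a finite measure, with integral $\mathbf E$, carrying variables $s$, $X$ and $Z(a,\varphi)$. The following properties are immediate from the definition and the truncation.

- The marginal of $(s,X)$ is Lebesgue measure on $[0,\lim t_n]\times\mathbb T$.
- $Z$ is bilinear, and $Z(ga,\varphi)=g(s,X)Z(a,\varphi)$ for smooth $g$.
- The law is invariant under a simultaneous translation of all test functions.

Let $\mathfrak h=\lim\bar h/\ell$. If $\varphi$ is supported in $[-N,N]$ with $N\ge1$, then
$$\mathbf E\,Z(a,\varphi)^2\le C\|a\|_*^2\|\varphi\|_2^2(1+N\mathfrak h),\tag{6.1}$$
where $C$ depends only on $t_*$. To see this, apply (3.4) to $\min(Z^2,z)/(4\|a\|_*^2\|\varphi\|_2^2)$. By the central limit theorem under $\mu_s$, its exponential moment is at most $2$ for large $n$. Let $n\to\infty$, then $z\to\infty$.

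### 6.2 Three identities

**Lemma 6.1.** *Let $\varphi_0,\varphi_1$ have disjoint supports, and let $g(s,X)$ be smooth. Let $\psi$ be smooth and bounded, with bounded derivatives.*

*(a) If $a,b\in\mathcal A_0$ and $\Pi a=0$, then*
$$\mathbf E\big[Z(a,\varphi_0)\,\psi(Z(b,\varphi_1))\big]=0 .$$

*(b) If $a,b$ are components of $\tilde u$, then*
$$\mathbf E\big[gZ(j^a,\varphi_0')Z(b,\varphi_1)\big]+\mathbf E\big[gZ(a,\varphi_0)Z(j^b,\varphi_1')\big]=0 .$$

*(c) If $b$ is a component of $\tilde u$, then*
$$\mathbf E\big[gZ(\Pi\theta,\varphi_0')\,\psi(Z(b,\varphi_1))\big]=0 .$$

By (6.1) and dominated convergence, (a) and (c) also hold for $\psi(z)=z$.

*Proof.* For a bounded family $\psi_y$, put
$$\bar\psi_x=\ell^{-1}\sum_y\varphi_0\big((x-y)/\ell\big)\psi_y,\qquad\Psi_x=\chi_x\bar\psi_x .$$
Below, $\psi_y$ depends only on sites near $y+\ell\operatorname{supp}\varphi_1$. Since the supports are disjoint, $\Psi_x$, $\mathcal D\Psi_x$ and $\mathcal D^2\Psi_x$ are $\sigma_i$-invariant for $|i-x|\le m$.

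**(a)** Take $\psi_y=\psi(Z_y(b^R,\varphi_1))$. Then $|\mathcal D\Psi|\prec\ell^{1/2}\chi$ and $\Psi^*\prec\ell^{1/2}$. For $a\in\mathcal N^\sharp$, Lemma 5.2(b) gives $|\langle a^R\Psi\rangle|\prec n^{1/2}$. On the other hand, (5.2) gives
$$\langle a^R\Psi\rangle=\ell^{-1/2}\langle Z(a^R,\varphi_0)\psi\rangle+O_\prec(\ell).$$
Divide by $n^{3/4}$ and use uniform integrability. This proves (a) for $a\in\mathcal N^\sharp$.

By Lemma 2.2, continuity in $(s,X)$ and a partition of unity, every $a\in\mathcal A_0$ with $\Pi a=0$ is a $\|\cdot\|_*$-limit of elements of $\mathcal N^\sharp$. Now use (6.1).

**(b)** For a component $b$ of $\tilde u$, summation by parts gives
$$\mathcal DZ_x(b,\varphi)=\ell^{-3/2}\sum_y\big(\varphi'(y/\ell)+O(1/\ell)\big)j^b_{x+y}+O(\ell^{-3/2}).\tag{6.2}$$
The sum is over $|y|\lesssim\ell$, and both $O(\cdot)$ terms are deterministic. By (3.8),
$$n^{-1}\big\langle|\ell\,\mathcal DZ(b,\varphi)-Z((j^b)^R,\varphi')|\big\rangle\to0 .$$

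Apply (3.7) to
$$G=\sum_xg_x\,\psi(Z_x(a,\varphi_0))\,\psi(Z_x(b,\varphi_1)).$$
Since $|D_iZ_x|\lesssim\ell^{-3/2}\mathbf e_i$, we have $|D_iG|\lesssim\ell^{-1/2}\mathbf e_i$. Thus $E_Q\int\mathcal DG=O_\prec(1)$. Multiply by $\ell/n$ and pass to the limit. Finally let $\psi$ tend to the identity, with $|\psi(z)|\le|z|$ and $|\psi'|\le1$.

**(c)** Fix $\delta>0$. The identity $Af=\omega+\nabla w$ in Proposition 2.3 does not involve $\lambda$, and the norms there are continuous in $\lambda$. Use a partition of unity, centre $w$, and multiply by $g$. We obtain $f\in\mathcal N^\sharp$, a $0$-odd $\omega\in\mathcal A$ and $w\in\mathcal A_0$ such that
$$Af=\omega+\nabla w,\qquad\sup_{s,X}\big(\|\omega\|_{L^2}+\|\mathfrak df\|_{L^2}+\|\Pi w-g\Pi\theta\|_{L^2}\big)\le\delta.\tag{6.3}$$
These functions stay fixed as $n\to\infty$. Constants written $C$ below do not depend on $\delta$.

Take $\psi_y=\psi(Z_y(b,\varphi_1))$, without truncation. For this field, (6.2), regularity and (3.8) give
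$$|\mathcal DZ|\lesssim\ell^{-1/4},\qquad|\mathcal D^2Z|\lesssim1,\qquad\langle|\mathcal D^2Z|\rangle\prec n\ell^{-1/2},\qquad|D_i\mathcal DZ|\lesssim\ell^{-5/4}\mathbf e_i .$$
Together with (5.1), these show that $\Psi$, $\mathcal D\Psi$ and $\mathcal D^2\Psi$ are multipliers of size $1$. They also show that $\Psi_i^*+(\mathcal D\Psi)^*_i\prec\ell^{-1/4}\mathbf e_i$, and that
$$\big\langle(\mathcal D\Psi)^2+(\mathcal D^2\Psi)^2+(\Psi^*)^2+((\mathcal D\Psi)^*)^2\big\rangle\prec n^{3/4}.\tag{6.4}$$
We now test the three terms of $Af=\omega+\nabla w$ against $\Psi$, at order $n^{1/4}$.

*The term $\omega$.* For fixed $a\in\mathcal A$, apply (3.4) to $n^{-1/4}(a^R)^2$. This gives
$$\lim n^{-1}\langle(a^R)^2\rangle\le t_*\sup_{s,X}\|a\|_{L^2}^2.\tag{6.5}$$
By (3.5) and (6.3), $|\langle\omega^R\Psi\rangle|\le(C\delta+o(1))n^{1/4}$.

*The term $Af$.* Apply Lemma 5.2(b) to $f$ and the multiplier $\mathcal D\Psi$. By (6.4),
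$$|\langle f^R\mathcal D\Psi\rangle|\prec n^{1/8}+n^{3/14}.$$
For $G=\sum_xf_x^R\Psi_x$, (5.5) and $|\nabla\Psi|\prec1/m$ give
$$D_iG=(\mathfrak df)^R_i\Psi_i+O_\prec\big(m^{-1}+\Psi_i^*+\mathbf 1\{\text{a defect near }i\}\big).$$
By (6.4) and (6.5), $\langle(DG)^2\rangle\le(C\delta^2+o(1))n$. Since $3/14<1/4$, Lemma 5.2(a) yields
$$|\langle(Af)^R\Psi\rangle|\le(C\delta+o(1))n^{1/4}.$$

*The term $\nabla w$.* Sum by parts, and use Lemma 5.1 and (5.2). This gives
$$\langle(\nabla w)^R\Psi\rangle=-\ell^{-3/2}\langle Z(w^R,\varphi_0')\psi\rangle+O_\prec(n^{3/14}).$$

Since $n\ell^{-3/2}=n^{1/4}$, the three estimates imply
$$\big|\mathbf E\big[Z(w,\varphi_0')\,\psi(Z(b,\varphi_1))\big]\big|\le C\delta .$$
By (a), we may replace $w$ by $\Pi w$. By (6.1) and (6.3), replacing $\Pi w$ by $g\Pi\theta$ costs at most $C\delta$. Let $\delta\to0$. ∎

### 6.3 Correlations are bounded by the entropy

**Proposition 6.2.** *Let $g$ be smooth and vanish almost everywhere on $\{\alpha(\lambda(s,X))=0\}$. Let $\varphi,\hat\varphi$ be smooth probability densities supported in disjoint compact intervals. Then, for $a,b\in\mathcal A_0$,*
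$$\big|\mathbf E\big[Z(ga,\varphi)Z(b,\hat\varphi)\big]\big|\le C\|g\|_\infty\|a\|_*\|b\|_*\,\mathfrak h ,$$
*where $C$ depends only on $t_*$.*

*Proof.* By dominated convergence, we may assume that $g$ vanishes near $\{\alpha=0\}$. For $\varphi_0,\varphi_1$ with disjoint supports, put
$$\mathcal M(a,b)=\mathbf E[Z(a,\varphi_0')Z(b,\varphi_1)]=-\mathbf E[Z(a,\varphi_0)Z(b,\varphi_1')].$$
The second equality follows from translation invariance and (6.1). Smooth functions of $(s,X)$ can be moved between the two arguments of $\mathcal M$.

Lemma 6.1(a) gives $\mathcal M(a,b)=\mathcal M(\Pi a,\Pi b)$. For $a,b$ with values in $\mathcal Q$ and any smooth $g_0$, parts (b) and (c) give
$$\mathcal M(\mathsf Ja,b)=\mathcal M(a,\mathsf Jb),\qquad\mathcal M(g_0\Pi\theta,b)=0 .$$
By Lemma 2.1, $g\Pi a=\sum_{k=0}^2g_k\mathsf J^k\Pi\theta$ with smooth coefficients $g_k$. Hence $\mathcal M(ga,b)=0$ for all $a,b\in\mathcal A_0$.

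Suppose that $\varphi$ lies to the left of $\hat\varphi$; the other case is symmetric. We have shown that
$$\mathbf E\big[Z(ga,\varphi(\cdot+z))\,Z(b,\hat\varphi(\cdot-z'))\big]$$
does not depend on $z,z'\ge0$. Average over $z,z'\in[0,N]$. The averaged test functions have squared $L^2$ norm at most $1/N$, and supports of size $O(N)$.

By Cauchy–Schwarz and (6.1), the correlation is at most
$$C\|g\|_\infty\|a\|_*\|b\|_*\,(N^{-1}+\mathfrak h).$$
Let $N\to\infty$. ∎

## 7. Proof of Proposition 3.1

**Step 1: the entropy is $o(\ell)$.** Take $H=\lambda$ in (3.9). By (N), both coefficients $g$ vanish almost everywhere on $\{\alpha=0\}$.

Fix $\varepsilon$ and one of the families (4.1). Let $Z$ and $\hat Z$ be the two fields corresponding to its brackets, and put $\vartheta_N=\zeta(Z/N)\zeta(\hat Z/N)$. On the support of $\vartheta_N$, we have $\ell\mathcal B=(1+o(1))Z\hat Z$. Therefore
$$\lim\ell^{-1}\langle\mathcal B\vartheta_N\rangle=\mathbf E[Z\hat Z\vartheta_N].$$
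As $N\to\infty$, this tends to $\mathbf E[Z\hat Z]$, which is $O(\mathfrak h)$ by Proposition 6.2.

The fields are tight under $\mu_s$. So Cauchy–Schwarz and the exponential moment in Proposition 4.1 give
$$\mu_s\exp\big(\tfrac c2L|\mathcal B_x|(1-\vartheta_N)\big)\le1+\delta_N,$$
where $\delta_N\to0$ uniformly in $n$, $s$ and $x$. By (3.4),
$$\langle|\mathcal B|(1-\vartheta_N)\rangle\lesssim\bar h+\delta_N\,n/L .$$
Letting $N\to\infty$ gives $\lim\ell^{-1}|\langle\mathcal B\rangle|\le C\mathfrak h$. The constant $C$ does not depend on $\varepsilon$.

Put $y=\lim h(t_n)/\ell$. From (3.9) and (4.2),
$$y\le C\big(\mathfrak h+(y\mathfrak h)^{1/2}+\varepsilon^{1/4}\big).$$
Letting $\varepsilon\to0$ gives $y\le C'\mathfrak h$.

The constant $C'$ is the same for every ultrafilter and every admissible sequence. In particular, we may replace $t_n$ by arbitrary smaller times. Hence
$$\sup_{t\le t_n}\Big(h(t)-C'\int_0^th(s)\,ds\Big)\le o(\ell).$$
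Gronwall's lemma gives $\sup_{t\le t_n}h(t)=o(\ell)$.

**Step 2: general test functions.** Let $H_n$ be bounded in $C^2$. Then the coefficients in (3.9) are bounded in $C^1$.

By Proposition 4.1, $\log\mu_s(e^{\pm zL\mathcal B_x})\lesssim z^2$ for small $z>0$. So (3.4) gives
$$|\langle\mathcal B\rangle|\lesssim\bar h/z+z\,n/L .$$
Since $\bar h=o(\ell)$, we have $\langle\mathcal B\rangle=o(\ell)$ for each fixed $\varepsilon$. Now (3.9) and (4.2) give
$$\limsup_n\ell^{-1}|E_Q\Delta_{t_n}(H_n)|\le C\varepsilon^{1/4}.$$
Letting $\varepsilon\to0$ proves Proposition 3.1, and with it Theorem 1. ∎
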